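\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\Cscr{\mathscr{C}}
\newcommand\Ccal{\mathcal{C}}
\newcommand\Gcal{\mathcal{G}}
\newcommand\Hcal{\mathcal{H}}
\newcommand\Kcal{\mathcal{K}}
\newcommand\Ncal{\mathcal{N}}
\newcommand\Vcal{\mathcal{V}}
\newcommand\Xcal{\mathcal{X}}
\newcommand\Mgot{\mathfrak{M}}
\newcommand\Igot{\mathfrak{I}}
\newcommand\bn{\mathbf{n}}
\newcommand\dvol{d\mathrm{vol}}
\newcommand\supp{\mathrm{supp}\,}

\begin{document}

\begin{center}
{\bf\LARGE The h-principle for minimal submanifolds of $\R^d$\\[2mm] in every dimension and codimension}
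\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace*{5mm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{0.1cm}
Let $N$ be a closed manifold of dimension $n\ge3$ and let $d>n$. We prove that every immersion $N\to\R^d$ becomes, after finitely many points are removed, regularly homotopic to a complete minimal immersion of finite total curvature, with approximation wherever it is already minimal (Theorem \ref{th:main}). It follows that every compact minimal submanifold with boundary can be approximated by complete ones of finite total curvature (Corollary \ref{cor:runge}), and that the compactifications of the latter are exactly the closed manifolds which immerse in $\R^d$ (Corollary \ref{cor:types}). For every open manifold we show that the space of minimal immersions is weakly homotopy equivalent to the space of all immersions (Theorem \ref{th:WHE}). Finally, every immersion of $N$ is a uniform limit of maps which are complete minimal immersions off a Cantor set (Theorem \ref{th:CY}). All of these results include the case of hypersurfaces.

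\vspace*{0.1cm}
\noindent{\bf Keywords}\hspace*{0.1cm} Minimal submanifold, h-principle, Runge approximation, finite total curvature, catenoid, Calabi--Yau problem.

\vspace*{0.1cm}
\noindent{\bf MSC (2020)}\hspace*{0.1cm} Primary 53C42. Secondary 53A10, 57R42, 58J05.
}
\end{quote}

\section{Introduction}\label{sec:intro}

Minimal surfaces in Euclidean spaces are flexible. They obey approximation theorems of Runge type, and they can be both complete and bounded. Forstneri\v c and L\'arusson \cite{FL} proved that the space of nonflat conformal minimal immersions of an open Riemann surface has the weak homotopy type predicted by topology alone. This theory, presented in the book \cite{AFL}, rests on the Weierstrass representation, which has no general counterpart in dimension three or higher. Our aim is to show that much of the flexibility survives in every dimension and codimension.

Let us fix the terminology. Manifolds are smooth and connected unless otherwise stated, and they need not be orientable. A manifold without boundary is {\em closed} if it is compact and {\em open} if it is not. A {\em disc} is a smoothly embedded closed ball of full dimension. Throughout, $n$ is the dimension of the source and $d>n$.

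An immersion $F\colon M\to\R^d$ is {\em minimal} if its mean curvature vector $H_F$ vanishes, and {\em complete} if the induced metric is complete. It has {\em finite total curvature} if its second fundamental form satisfies $\int_M|A_F|^n\,\dvol_F<\infty$. An end is {\em planar} if it is the graph, over the complement of a ball in an affine $n$-plane, of a map which tends to zero at infinity together with its gradient. If $M$ is the union of a compact set and finitely many planar ends, we add a point to each end, using the chart $x/|x|^2$. The resulting closed manifold is the {\em compactification} of $F$.

Our main result is an h-principle with approximation for complete minimal submanifolds of finite total curvature.

\begin{theorem}\label{th:main}
Let $N$ be a closed manifold of dimension $n\ge3$, and let $f\colon N\to\R^d$ be an immersion which is minimal on a neighborhood of a compact (possibly empty) set $K\subset N$. Let $\epsilon>0$ and $m\in\N$. For every sufficiently large integer $k$ there are a set $P\subset N\setminus K$ of $k$ points and a complete minimal immersion
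\[
 F\colon N\setminus P\longrightarrow\R^d
\]
of finite total curvature, with $k$ planar ends, such that
\begin{itemize}
\item[\rm(1)] $\|F-f\|_{\Cscr^m(K)}<\epsilon$;
\item[\rm(2)] $\|F-f\|_{\Cscr^1}<\epsilon$ outside $k$ pairwise disjoint discs around the points of $P$, each of diameter less than $\epsilon$, whose total volume is less than $\epsilon$;
\item[\rm(3)] $F$ is regularly homotopic to $f|_{N\setminus P}$, and its compactification is diffeomorphic to $N$.
\end{itemize}
\end{theorem}

Nothing is assumed about $f$ outside $K$, and no symmetry or nondegeneracy is required. The points of $P$ play the role of the poles in Runge's theorem on rational approximation. Indeed, we obtain the following analogue of that theorem.

\begin{corollary}\label{cor:runge}
Let $M$ be a compact manifold with boundary, of dimension $n\ge3$. Every minimal immersion $M\to\R^d$ is a limit in $\Cscr^\infty(M)$ of restrictions of complete minimal immersions of finite total curvature, each defined on the double of $M$ minus a finite set.
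\end{corollary}

Anderson \cite{Anderson} showed that for $n\ge3$, every complete minimal submanifold of finite total curvature has finitely many ends, all planar. It therefore has a compactification. Our next result determines which closed manifolds arise in this way.

\begin{corollary}\label{cor:types}
For a closed manifold $N$ of dimension $n\ge3$, the following are equivalent.
\begin{itemize}
\item[\rm(a)] $N$ admits an immersion into $\R^d$.
\item[\rm(b)] $N$ is the compactification of a complete minimal immersion into $\R^d$ with finitely many ends, all planar.
\item[\rm(c)] For every sufficiently large $k$, $N$ is the compactification of a complete minimal immersion into $\R^d$ of finite total curvature with $k$ planar ends.
\end{itemize}
\end{corollary}

For surfaces, approximation by complete minimal surfaces of finite total curvature is due to L\'opez \cite{Lopez} in $\R^3$ and to Alarc\'on and L\'opez \cite{AL} in higher codimension. In higher dimensions, the earlier results known to us construct particular families. The closest is that of Fakhi and Pacard \cite{FP}. They attach small catenoidal ends one at a time to a nondegenerate minimal hypersurface, and obtain examples which are spheres with finitely many punctures. Aryan and McWeeney \cite{AM} recently modified this construction to find complete, improperly embedded hypersurfaces with infinitely many ends. Examples of codimension $n$ were given by Arezzo and Pacard \cite{AP}.

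We turn to the question studied in \cite{FL}, the homotopy type of the space of minimal immersions. Denote by $\Igot(M,\R^d)$ the space of all immersions $M\to\R^d$ with the $\Cscr^\infty$ compact-open topology, and by $\Mgot(M,\R^d)$ the subspace of minimal ones.

\begin{theorem}\label{th:WHE}
For every open manifold $M$ of dimension $n\ge2$, the inclusion
\[
 \Mgot(M,\R^d)\hookrightarrow\Igot(M,\R^d)
\]
is a weak homotopy equivalence.
\end{theorem}

This follows from the parametric h-principle with approximation in Theorem \ref{th:PHP}. By the Smale--Hirsch theorem \cite{Hirsch,Gromov}, $\Mgot(M,\R^d)$ thus has the weak homotopy type of the space of fibrewise linear injections $TM\to\R^d$. For an orientable surface, this is the homotopy type found in \cite[Corollary 1.3]{FL}. That result is finer than ours in dimension two, since it keeps the conformal structure fixed.

Our last result concerns the Calabi--Yau problem. It shows that complete bounded minimal submanifolds are dense among all submanifolds, if Cantor sets of ends are allowed.

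\begin{theorem}\label{th:CY}
Let $f\colon N\to\R^d$, $K$, $\epsilon$ and $m$ be as in Theorem \ref{th:main}. There are a Cantor set $\Gamma\subset N\setminus K$ and a continuous map $F\colon N\to\R^d$ such that $F|_{N\setminus\Gamma}$ is a complete minimal immersion, $\sup_N|F-f|<\epsilon$, and $\|F-f\|_{\Cscr^m(K)}<\epsilon$.
\end{theorem}

For surfaces, the corresponding results are due to Nadirashvili \cite{Nad}, to Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c and L\'opez \cite{ADFL}, and, with Cantor ends, to Forstneri\v c \cite{F}. We use their device of moving orthogonally to the accumulated displacement.

The proof of Theorem \ref{th:main} has a mechanical interpretation. An immersion $f$ is a membrane which can be held in equilibrium by a distributed normal force. A small catenoidal neck, joining the membrane to a nearly tangent plane, exerts a concentrated normal force. We replace the distributed force by $k$ concentrated ones and let $k\to\infty$. Each attached plane is free to move and tilt, so the necks need not satisfy any balancing condition. Technically, we fill in each neck by a disc and regard the mean curvature of that disc as a source term. These sources stay bounded and converge weakly to $H_f$, so a fixed point argument applies uniformly in $k$. The attached planes can be replaced by other submanifolds (Theorem \ref{th:graft}), and this gives Theorem \ref{th:CY}.

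Several ingredients have precedents. The analysis on a single catenoid in Section \ref{sec:neck} is a variant of that in \cite{FP}. Many small necks balance mean curvature in the doubling constructions of Kapouleas \cite{Kap}, and the passage from many small holes to a distributed term is familiar from homogenization \cite{CM}. The use of unique continuation to remove a cokernel goes back to Lax \cite{Lax}. In Section \ref{sec:PHP} we push singularities off to infinity, as in Gromov's treatment of open manifolds \cite{Gromov}.

We should also say what is not proved. Our immersions need not be embeddings, and we do not estimate $k$. Punctures cannot be avoided in Theorem \ref{th:main}: a single planar end forces a plane by the monotonicity formula, and a hypersurface with two such ends is a catenoid \cite{Schoen}. Theorem \ref{th:WHE} removes no points, but it says nothing about completeness. We do not know whether every immersion of an open manifold of dimension $n\ge3$ is regularly homotopic to a complete minimal immersion of the same manifold.

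We close the introduction with some instances of Corollary \ref{cor:types}.

\begin{example}
1. Every stably parallelizable closed $n$-manifold, $n\ge3$, immerses in $\R^{n+1}$ \cite{Hirsch}. It is therefore the compactification of a complete minimal hypersurface of finite total curvature. This applies to all closed orientable $3$-manifolds, all compact Lie groups of dimension at least three, and all exotic spheres.

2. By Whitney's immersion theorem, every closed manifold of dimension $n\ge3$ occurs in $\R^{2n-1}$. The complex projective plane occurs in $\R^7$ but not in $\R^6$.
\end{example}

\section{Preliminaries}\label{sec:prelim}

Fix $p>n$. Let $f\colon N\to\R^d$ be an immersion, let $\Ncal\subset N\times\R^d$ be a smooth subbundle complementary to the tangent bundle, and let $\pi$ be the fibrewise orthogonal projection onto $\Ncal$. Except in Section \ref{sec:neck}, $\Ncal$ is the normal bundle. For a section $u$ of $\Ncal$ with small $\Cscr^1$ norm, define the section $\Hcal(u)$ by
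\begin{equation}\label{eq:H}
 \Hcal(u)\,\dvol_f=\pi(H_{f+u})\,\dvol_{f+u}.
\end{equation}
Then $f+u$ is minimal exactly where $\Hcal(u)=0$. Up to sign, $\Hcal$ is the Euler--Lagrange operator of the volume, so it is quasilinear and of divergence form. Write
\[
 \Hcal(u)=\Hcal(0)+Lu+Q(u),
\]
where $L$ is the linearization at $0$.

Let $N$ be compact and $\Ncal$ the normal bundle. Then $\Hcal(0)=H_f$, and $L$ is the normal Laplacian plus a symmetric operator of order zero. If $u$ and $u'$ have $\Cscr^1$ norm at most $\eta$, with $\eta$ small, then
\begin{equation}\label{eq:Q}
 \|Q(u)\|_{L^p}\le C\eta\|u\|_{W^{2,p}},\qquad
 \|Q(u)-Q(u')\|_{W^{-1,p}}\le C\eta\|u-u'\|_{W^{1,p}}.
\end{equation}
The second estimate uses the divergence form. We record three standard facts about sections with small $\Cscr^1$ norm.

\begin{itemize}
\item[\rm(F1)] A section $u\in W^{2,p}$ is smooth wherever $\Hcal(u)$ is smooth, with the usual elliptic estimates. In particular, suppose that $f$ and $f+u_i$ are minimal on a fixed neighborhood of a compact set $K$, and that $u_i$ is bounded in $W^{2,p}$ and tends to $0$ in $\Cscr^1$. Then $u_i\to0$ in every $\Cscr^m(K)$.
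\item[\rm(F2)] If $\Hcal(u)=\Hcal(u')$ on a domain $\Omega$ of sufficiently small diameter and $u=u'$ on $b\Omega$, then $u=u'$ on $\Omega$. To see this, test the equation with $u-u'$. The volume integrand is uniformly convex in $\nabla u$ near $0$, and the Poincar\'e inequality absorbs the lower order terms.
\item[\rm(F3)] If $u_i\to u$ in $\Cscr^1$ and $u_i$ is bounded in $W^{2,p}$, then $\Hcal(u_i)\to\Hcal(u)$ weakly in $L^p$.
\end{itemize}

The following lemma allows us to change the mean curvature by a term which is bounded but only weakly small. Since the inclusion $L^p\subset W^{-1,p}$ is compact, the weak topology on a bounded subset of $L^p$ is given by the $W^{-1,p}$ norm.

\begin{lemma}\label{lem:solve}
Let $f\colon N\to\R^d$ be an immersion of a compact manifold, possibly with boundary, and let $U$ be a nonempty open subset of its interior. Given $A,\eta>0$, there is $\vartheta>0$ with the following property. For every normal section $s$ with
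\[
 \|s\|_{L^p}\le A,\qquad\|s\|_{W^{-1,p}}\le\vartheta,
\]
there are a section $u\in W^{2,p}$ and a smooth section $e$, supported in a fixed compact subset of $U$, such that
\begin{equation}\label{eq:solve}
 \Hcal(u)=H_f+s+e,\qquad\|u\|_{\Cscr^1}\le\eta,\quad\|e\|_{\Cscr^1}\le\eta,\quad\|u\|_{W^{2,p}}\le CA.
\end{equation}
Here $C$ depends only on $f$ and $U$. The pair $(u,e)$ vanishes when $s=0$, and it depends continuously in $\Cscr^1$ on $s$ in the weak topology.

The same holds, with uniform constants, for a continuous family $f_t$ parametrized by a compact metric space. If $s_t$ is a continuous family of smooth sections, then so is $u_t$.
\end{lemma}

\begin{proof}
Impose the Dirichlet condition on $bN$. The operator $L$ is Fredholm from $W^{1,p}_0$ to $W^{-1,p}$ and from $W^{2,p}\cap W_0^{1,p}$ to $L^p$. In both cases its range is the annihilator of its kernel $\Kcal$, which consists of smooth sections. Choose a smooth function $\chi\ge0$, not identically zero, with compact support in $U$. By unique continuation \cite{Aron}, $\int\chi|w|^2>0$ for every nonzero $w\in\Kcal$. Hence $\chi\Kcal$ is a complement of the range. We obtain a linear operator $g\mapsto(Gg,Eg)$, with $Eg\in\chi\Kcal$, such that $LGg-Eg=g$ and
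\[
 \|Gg\|_{W^{2,p}}\le C_0\|g\|_{L^p},\qquad\|Gg\|_{W^{1,p}}+\|Eg\|_{\Cscr^1}\le C_0\|g\|_{W^{-1,p}}.
\]

Consider the set of sections with $\|u\|_{W^{2,p}}\le2C_0A$ and $\|u\|_{W^{1,p}}\le2C_0\vartheta$. It is closed in $W^{1,p}$. By the interpolation inequality
\[
 \|u\|_{\Cscr^1}\le C\|u\|_{W^{1,p}}^{1-n/p}\|u\|_{W^{2,p}}^{n/p},
\]
its elements are as small in $\Cscr^1$ as we wish when $\vartheta$ is small. By \eqref{eq:Q}, the map $u\mapsto G(s-Q(u))$ then preserves this set and is a contraction in the $W^{1,p}$ norm. Its fixed point $u$ and the section $e=E(s-Q(u))$ satisfy \eqref{eq:solve}. They depend continuously on $s$ in $W^{1,p}$, and hence in $\Cscr^1$ by interpolation.

In a family, orthogonal projection identifies the normal bundles for nearby values of $t$. A Neumann series extends the right inverse $(G,E)$ to these values, and a partition of unity in $t$ patches the local right inverses together. The same contraction then applies. The last assertion follows from elliptic regularity up to the boundary.
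\end{proof}

On a manifold with finitely many Euclidean ends, we use the weighted Sobolev spaces $W^{k,p}_\mu$ with the norms
\[
 \|u\|_{k,\mu}^p=\sum_{i\le k}\int|\nabla^iu|^p\,\langle x\rangle^{(i-\mu)p-n},\qquad\langle x\rangle=(1+|x|^2)^{1/2}.
\]
They satisfy $|u|+\langle x\rangle|\nabla u|\le C\langle x\rangle^\mu\|u\|_{2,\mu}$. We need two facts from \cite{Bartnik,LM}, for $n\ge3$. First, let $L$ be formally self-adjoint and elliptic, with coefficients approaching those of the Euclidean Laplacian at a polynomial rate on the ends, and let $\mu\notin\mathbb Z$. Then $L\colon W^{2,p}_\mu\to W^{0,p}_{\mu-2}$ is Fredholm, and its cokernel is represented by the solutions of $Lw=0$ with $|w|+\langle x\rangle|\nabla w|=o(|x|^{2-n-\mu})$. Second, the Laplacian on $\R^n$ is an isomorphism between these spaces when $2-n<\mu<0$.

\begin{lemma}\label{lem:plane}
Let $f$ be the inclusion of $\R^n$ in $\R^d$, $n\ge3$. For every sufficiently small $s\in W^{0,p}_{-5/2}$, the equation $\Hcal(u)=s$ has a unique small solution $u\in W^{2,p}_{-1/2}$. We have $\|u\|_{2,-1/2}\le C\|s\|_{0,-5/2}$, and $s\mapsto u$ is weakly continuous. If $s$ has compact support, then the end of the graph of $u$ is minimal and planar, and it has finite total curvature.
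\end{lemma}

\begin{proof}
Here $L=\Delta$ and $Q(u)=O(|\nabla u|^2|\nabla^2u|)$, so the contraction principle applies. Weak continuity follows from (F3) and uniqueness. Outside the support of $s$, rescaled interior estimates give $\nabla^iu=O(|x|^{-1/2-i})$, which implies the last assertion.
\end{proof}

\section{A lemma on small catenoidal necks}\label{sec:neck}

In this section $n\ge3$. Write points of $\R^d=\R^n\times\R^{d-n}$ as $(x,y)$, and fix a unit vector $\bn\in\R^{d-n}$. Set
\[
 \gamma(t)=\int_t^\infty\frac{d\sigma}{\sqrt{\sigma^{2n-2}-1}}=\frac{t^{2-n}}{n-2}+O(t^{4-3n}),\qquad T=\gamma(1).
\]
The {\em catenoid} is the minimal submanifold
\[
 \Ccal=\bigl\{\bigl(x,\pm(T-\gamma(|x|))\bn\bigr):|x|\ge1\bigr\}\subset\R^n\times\R\bn.
\]
The two signs define its upper and lower halves. Choose a bundle $\Ncal$ complementary to $T\Ccal$ which equals $\{0\}\times\R^{d-n}$ where $|x|\ge2$. The corresponding operator $L$ is the Jacobi operator, transported by the projection of $\Ncal$ onto the normal bundle. On the ends,
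\begin{equation}\label{eq:Lends}
 L=\Delta_{\R^n}+O(|x|^{2-2n})\nabla^2+O(|x|^{1-2n})\nabla.
\end{equation}
Moreover, if $|\nabla\phi|+|\phi|/|x|\le\theta$ with $\theta$ small, then
\begin{equation}\label{eq:Qcat}
 |Q(\phi)|\le C\theta\bigl(|\nabla^2\phi|+|x|^{-1}|\nabla\phi|+|x|^{-2}|\phi|\bigr).
\end{equation}

\begin{lemma}\label{lem:cat}
The operator $L\colon W^{2,p}_{3/2}\to W^{0,p}_{-1/2}$ on $\Ccal$ has a bounded right inverse $\Gcal$.
\end{lemma}

\begin{proof}
It suffices to show that a Jacobi field $w$ with $|w|+|x||\nabla w|=o(|x|^{1-n})$ vanishes. Its components orthogonal to $\R^n\times\R\bn$ are harmonic, so they vanish by the maximum principle. Expand the remaining component in spherical harmonics, and let $\varphi$ be a coefficient of degree $i$. It is a function of arc length on the profile curve.

Horizontal translations give the positive solution $\varphi_1=|x|^{1-n}$ of the equation of degree one. For $i\ge1$, the quotient $z=\varphi/\varphi_1$ satisfies
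\[
 \bigl(|x|^{n-1}\varphi_1^2z'\bigr)'=\bigl(i(i+n-2)-(n-1)\bigr)|x|^{n-3}\varphi_1^2z
\]
and tends to zero at both ends. Hence $z=0$.

The vertical translation gives a solution $\varphi_0$ of degree zero which tends to $\pm1$ at the ends. For $i=0$, the Wronskian $|x|^{n-1}(\varphi'\varphi_0-\varphi\varphi_0')$ is constant and tends to zero. So $\varphi$ is a multiple of $\varphi_0$, and it vanishes because it decays.
\end{proof}

From now on we take $p=8n(n-1)$. Fix constants $c\in(0,1)$ and $\Lambda>1$. For small $\ell>0$ put
\begin{equation}\label{eq:scales}
 r=c\ell,\qquad\rho=\ell^{-1/(n-1)},\qquad\kappa=\ell\rho^{1/6}.
\end{equation}
Note that $\ell\le\rho^{-2}$ and $\ell^{1-n/p}=\ell\rho^{1/8}$. For maps $w$ from the ball $B_r\subset\R^n$ to $\R^{d-n}$ we use the norm
\[
 \|w\|_*=r^{-1}\|w(r\,\cdot)\|_{W^{2,p}(B_1)}.
\]
It controls the slope of $w$ and is unchanged when the graph and $r$ are rescaled together. Let
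\[
 \Vcal=\{v\in W^{2,p}_{3/2}(\Ccal,\Ncal):\|v\|_{2,3/2}\le\ell\rho^{-3/4}\}.
\]

A {\em neck datum} consists of
\begin{itemize}
\item a number $\tau$ with $\Lambda^{-1}\ell^n\le\tau^{n-1}\le\Lambda\ell^n$;
\item a section $v\in\Vcal$;
\item harmonic maps $h_\pm\colon B_r\to\R^{d-n}$ with $h_\pm(0)=0$, $\nabla h_\pm(0)=0$ and $\|h_\pm\|_*\le\Lambda\kappa$.
\end{itemize}
The number $R=r/\tau$ is then comparable to $\rho$. Let $\Ccal_R=\Ccal\cap\{|x|\le R\}$. Fix a cut-off function $\chi$ on $\Ccal$ which vanishes for $|x|\le2$ and equals $1$ for $|x|\ge3$. On the two halves of $\Ccal_R$ define
\[
 \phi=v+\chi\,\tau^{-1}h_\pm(\tau x).
\]
The {\em neck} of the datum is the immersion $\tau(\mathrm{id}+\phi)\colon\Ccal_R\to\R^d$. Over the annulus $r/4\le|x|\le r$ its two halves are the graphs of $\pm\tau T\bn+h_\pm+\gamma_\pm+v_\pm$, where
\[
 \gamma_\pm(x)=\mp\tau\gamma(|x|/\tau)\bn,\qquad v_\pm(x)=\tau v(x/\tau)\ \text{on the respective half}.
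\]
Let $\zeta(x)$ be a fixed smooth function of $|x|/r$ which vanishes for $|x|\le r/4$ and equals $1$ for $|x|\ge r/2$. The two {\em fillings} of the neck are the graphs over $B_r$ of
\begin{equation}\label{eq:fill}
 \psi_\pm=h_\pm+\zeta(\gamma_\pm+v_\pm).
\end{equation}
After translation by $\pm\tau T\bn$, they agree with the neck over $|x|\ge r/2$. Finally, set
\begin{equation}\label{eq:vnew}
 v'=-\Gcal\bigl(\mathbf1_{\Ccal_R}(\Hcal(\phi)-Lv)\bigr).
\end{equation}
Applying $L$, we see that {\em the neck is minimal if $v'=v$}.

\begin{lemma}\label{lem:neck}
For small $\ell$, every neck datum has the following properties.
\begin{itemize}
\item[\rm(i)] $v'\in\Vcal$.
\item[\rm(ii)] $\|\zeta\gamma_\pm\|_*\le C\ell$ and $\|\zeta v_\pm\|_*\le C\ell\rho^{-1/4}$. Hence $\|\psi_\pm\|_*\le C\kappa$.
\item[\rm(iii)] The mean curvature vectors $H_\pm$ of the fillings satisfy
\[
 \|H_\pm\|_{L^p}\le C\ell^{n/p},\qquad\int_{|x|<3r/4}H_-\,\dvol=-\omega\tau^{n-1}\bn+o(\ell^n),
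\]
where $\omega$ is the volume of the unit sphere in $\R^n$.
\end{itemize}
The constants and the rate in $o(\ell^n)$ depend only on $n$, $d$, $c$ and $\Lambda$.
\end{lemma}

\begin{proof}
Let $h=\tau^{-1}h_\pm(\tau x)$. This map is harmonic and vanishes to second order at $0$, so
\[
 |\nabla^ih|\le C\kappa R^{-1}|x|^{2-i}\qquad(i=0,1,2;\ |x|\le R/2).
\]
For $R/2\le|x|\le R$ the same bounds hold in the sense of $L^p$ averages. Together with \eqref{eq:Lends}, this gives on $\Ccal_R$
\[
 \|\chi h\|_{2,3/2}\le C\kappa\rho^{-1/2},\qquad\|L(\chi h)\|_{0,-1/2}\le C\kappa\rho^{-1}=C\ell\rho^{-5/6}.
\]
Also $|\nabla v|+|v|/|x|\le C\ell\rho^{-3/4}R^{1/2}\le C\kappa$ on $\Ccal_R$. Hence \eqref{eq:Qcat} applies with $\theta=C\kappa$, and
\[
 \|Q(\phi)\|_{0,-1/2}\le C\kappa^2\rho^{-1/2}\le C\ell\rho^{-2}.
\]
Since $\Hcal(\phi)-Lv=L(\chi h)+Q(\phi)$, we get $\|v'\|_{2,3/2}\le C\ell\rho^{-5/6}\le\ell\rho^{-3/4}$. This proves (i).

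By scaling, $\|\zeta\gamma_\pm\|_*\le CR^{1-n}$ and $\|\zeta v_\pm\|_*\le CR^{1/2}\|v\|_{2,3/2}$. This proves (ii).

For (iii), recall that $h_\pm$ is harmonic. Therefore
\[
 H_\pm=\Delta(\zeta\gamma_\pm)+\Delta(\zeta v_\pm)+O(|\nabla\psi_\pm||\nabla^2\psi_\pm|).
\]
The first term is pointwise bounded by $C\tau^{n-1}r^{-n}\le C$. By (ii), the other two have $L^p$ norm at most $C\ell^{n/p}(\rho^{-1/4}+\kappa^2/\ell)=o(\ell^{n/p})$. The volume element of a filling is $(1+O(\kappa^2))\,dx$. By the divergence theorem, the integral of $\Delta(\zeta\gamma_-)$ over $|x|<3r/4$ equals $-\omega\tau^{n-1}(1+o(1))\bn$.
\end{proof}

\section{The h-principle for complete minimal submanifolds of finite total curvature}\label{sec:main}

We prove Theorem \ref{th:main} in a more general form, in which the attached planes may be replaced by closed submanifolds.

\begin{definition}
A {\em scion} is an immersion $g\colon E\to\R^d$ of an $n$-manifold, together with an open set $U\subset E$ and a marked point outside $\overline U$, of one of the following two kinds:
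\begin{itemize}
\item $g$ is the inclusion of an affine $n$-plane and $U=\varnothing$;
\item $E$ is closed and $U$ contains $\supp H_g$.
\end{itemize}
The scion is {\em tangent to $f$ at $o\in N$} if its value and tangent plane at the marked point are those of $f$ at $o$.
\end{definition}

\begin{theorem}\label{th:graft}
Let $f\colon N\to\R^d$ be an immersion of a closed manifold of dimension $n\ge3$. Let $W\subset N$ be a compact set containing $\supp H_f$ in its interior, and let $V$ be an open neighborhood of $W$. Assume that for each $o\in V$ we are given a scion tangent to $f$ at $o$, and that there are only finitely many of these scions up to rigid motions. Let $\epsilon>0$ and $m\in\N$.

For every sufficiently large $k$ there are points $o_1,\dots,o_k\in V$, with scions $(g_j,E_j,U_j)$, pairwise disjoint discs $\Delta_j\subset V$ around them, and discs $\Delta_j'\subset E_j\setminus\overline U_j$ around the marked points, with the following property. The connected sum of $N$ with $E_1,\dots,E_k$, in which a cylinder joins $b\Delta_j$ to $b\Delta_j'$, has an immersion $F$ into $\R^d$ such that
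\begin{itemize}
\item[\rm(a)] $F$ is minimal outside $\bigcup_jU_j$;
\item[\rm(b)] $F$ is $\epsilon$-close to $f$ in $\Cscr^1(N\setminus\bigcup_j\Delta_j)$ and in $\Cscr^m(N\setminus V)$;
\item[\rm(c)] $F$ maps the $j$-th cylinder into the ball of radius $\epsilon$ about $f(o_j)$;
\item[\rm(d)] if $E_j$ is closed, then $F$ is $\epsilon$-close to $g_j$ in $\Cscr^1(E_j\setminus\Delta_j')$; if $E_j$ is a plane, then it gives a planar end of finite total curvature;
\item[\rm(e)] the discs $\Delta_j$ and $\Delta_j'$ have diameters less than $\epsilon$, the $\Delta_j$ have total volume less than $\epsilon$, and every ball of radius $\epsilon$ centered in $W$ contains some $\Delta_j$.
\end{itemize}
\end{theorem}

Connected sum with the standard sphere does not change $N$, and connected sum with $\R^n$ removes a point. In both cases we identify the manifolds by a diffeomorphism which is the identity outside the discs $\Delta_j$.

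We first deduce the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{th:main}]
Apply Theorem \ref{th:graft} with $V=N\setminus K$, taking the affine tangent planes of $f$ as scions. This gives a minimal immersion $F\colon N\setminus P\to\R^d$ satisfying (1) and (2). By (d), it is complete and has finite total curvature and $k$ planar ends. Its compactification is the connected sum of $N$ with standard spheres.

The identity of $N\setminus P$ is isotopic through embeddings to an embedding whose image avoids the discs. On that image $F$ is $\Cscr^1$-close to $f$, so the linear homotopy between them is regular if $\epsilon$ is small. This proves (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:runge}]
Let $f\colon M\to\R^d$ be a minimal immersion. After precomposing with an embedding of $M$ into its interior which is close to the identity, it suffices to approximate $f$ on a compact subset $K$ of the interior.

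Realize the double $N$ as the smoothed boundary of $M\times[0,1]$, so that it contains a neighborhood of $K$ in $M\times\{1\}$. The differential of $f\times\mathrm{id}$ gives a fibrewise injection $TN\oplus\R\to\R^{d+1}$. Near $K$ it sends the second summand to the last coordinate direction. Since $n<d$, the map $N\to S^d$ defined by the second summand is homotopic to this constant direction, relative to a neighborhood of $K$. Lift the homotopy to $SO(d+1)$, apply it to the injection, and project to $\R^d$. We obtain a fibrewise injection $TN\to\R^d$ equal to $df$ near $K$. By Hirsch's theorem \cite{Hirsch}, there is an immersion $N\to\R^d$ equal to $f$ near $K$. Now apply Theorem \ref{th:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:types}]
Theorem \ref{th:main} shows that (a) implies (c), and (c) clearly implies (b). Assume (b). Cutting off the graphing maps, we obtain an immersion whose ends lie in affine planes. Compose it with an inversion whose center lies neither in its image nor on these planes. The result extends to an immersion of $N$.
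\end{proof}

\begin{proof}[Proof of Theorem \ref{th:graft}]
We shall choose constants in the order $c$, $\lambda$, $\Lambda$, $A$, $\eta$, $\vartheta$, and finally take $k$ large. Terms written $o(\cdot)$ refer to $k\to\infty$ and are uniform in all the unknowns.

\smallskip
{\bf Step 1: the points and the forces.}
For small $\ell$, choose a maximal $\ell$-separated set $\{y_i\}$ in $W$. It has between $c_1\ell^{-n}$ and $c_2\ell^{-n}$ elements. Partition $W$ into measurable cells $Z_i$, with $Z_i$ contained in the ball of radius $\ell$ about $y_i$. Given $k$, define $\ell$ by $k=2c_2\ell^{-n}$, and fix an integer $J\ge2c_2/c_1$. We can then write $k=\sum_ib_i$ with integers $2\le b_i\le J$.

Choose $b_i$ points within distance $\ell/4$ of $y_i$, and call all these points $o_1,\dots,o_k$. If $c$ is small, we can arrange that the balls of radius $5r=5c\ell$ about them are pairwise disjoint and have total volume less than $\epsilon$. For large $k$ they lie in $V$. We use the notation \eqref{eq:scales}.

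Give the points belonging to $y_i$ the weights $m_j=1,\dots,1,1-b_i$, whose sum is zero, and choose a unit normal vector $\nu_i$ at $y_i$. For a normal section $e$ with $\|e\|_{\Cscr^1}\le1$, define a normal vector at $o_j$ by
\[
 q_j(e)=\pi_{o_j}\Bigl(\lambda\ell^nm_j\nu_i+\frac1{b_i}\int_{Z_i}(H_f+e)\,\dvol_f\Bigr).
\]
We fix $\lambda$ so large that $|q_j(e)|$ is comparable to $\ell^n$. This is the only purpose of the first term. We have $|q_j(e)-q_j(0)|\le C\ell^n\|e\|_{\Cscr^1}$, and summing over the points belonging to $y_i$ gives
\begin{equation}\label{eq:cell}
 \sum_jq_j(e)=\int_{Z_i}(H_f+e)\,\dvol_f+O(\ell^{n+1}).
\end{equation}

By a {\em frame} we mean a rigid motion of $\R^d$. Fix a reference frame $\Phi_j$ taking $0$ to $f(o_j)$, $\R^n\times\{0\}$ to the affine tangent plane there, and the direction $\bn$ to that of $-q_j(0)$.

\smallskip
{\bf Step 2: the unknowns.}
For an affine map $a(x)=a_0+a_1x$ from $\R^n$ to $\R^{d-n}$, put $|a|=|a_0|/r+|a_1|$. Let $\Xcal$ be the set of tuples $(s,s_j,v_j,a_j^\pm)_{j=1,\dots,k}$, where
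\begin{itemize}
\item $s$ is a normal section of $f$ with $\|s\|_{L^p}\le A$ and $\|s\|_{W^{-1,p}}\le\vartheta$;
\item $s_j$ is a normal section of $g_j$ of norm at most $\vartheta$ in $L^p$, or in $W^{0,p}_{-5/2}$ if $E_j$ is a plane (with the origin at the marked point);
\item $v_j\in\Vcal$;
\item $a_j^\pm$ are affine maps with $|a_j^\pm|\le\kappa$.
\end{itemize}
In the weak topology, $\Xcal$ is compact, convex and metrizable.

Given $A$ and a small $\eta$, choose $\vartheta$ so that Lemma \ref{lem:solve} applies to $s$, with $U$ the interior of $W$. We also require that Lemma \ref{lem:solve} (with $U=U_j$) or Lemma \ref{lem:plane} applies to each $s_j$. This is possible independently of $k$, because there are finitely many scions up to congruence. We obtain solutions of
\begin{equation}\label{eq:bases}
 \Hcal(u)=H_f+s+e\ \text{ on }N,\qquad\Hcal(u_j)=H_{g_j}+s_j+e_j\ \text{ on }E_j,
\end{equation}
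with $e_j=0$ for a plane. All these sections have $\Cscr^1$ norm at most $\eta$, and the norms of $u$ and $u_j$ in $W^{2,p}$ (weighted, for a plane) are bounded independently of $k$.

\smallskip
{\bf Step 3: a map on $\Xcal$.}
Fix an element of $\Xcal$ and an index $j$. We treat two pointed immersions at once. The sign $-$ refers to $f+u$ near $o_j$, and the sign $+$ refers to $g_j+u_j$ near its marked point.

Let $\hat q_j$ be the vector normal to $f+u$ at $o_j$ with $\pi_{o_j}\hat q_j=q_j(e)$, and define $\tau_j$ by
\[
 \omega\tau_j^{n-1}=|\hat q_j|.
\]
Choose frames $\widehat\Phi_j^\pm$ taking $0$ and $\R^n\times\{0\}$ to the respective point and affine tangent plane. We require that $\widehat\Phi_j^-$ takes the direction $\bn$ to that of $-\hat q_j$. Applying the Gram--Schmidt process to $\Phi_j$, we make these choices continuous and within $O(\eta)$ of $\Phi_j$.

In these frames the two immersions are locally graphs of maps $\hat w_\pm$ whose $1$-jets vanish at $0$ and whose second derivatives are bounded in $L^p$. By Morrey's inequality,
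\begin{equation}\label{eq:what}
 \|\hat w_\pm\|_*\le C_A\ell^{1-n/p}=C_A\ell\rho^{1/8}=o(\kappa),
\end{equation}
and the same holds on the ball of radius $2r$.

For an affine map $a$, let $M_a$ be the exponential of the skew-symmetric map $(x,y)\mapsto(-a_1^ty,a_1x)$, followed by translation by $(0,a_0)$. Put $\Phi_j^\pm=\widehat\Phi_j^\pm\circ M_{a_j^\pm}$. In the frames $\Phi_j^\pm$, the two immersions are graphs over $B_r$ of maps $w_\pm$ with
\begin{equation}\label{eq:w}
 \|w_\pm\|_*\le C\kappa,\qquad\sup_{B_r}|w_\pm-\hat w_\pm+a_j^\pm|\le C\kappa^2r.
\end{equation}
By \eqref{eq:what}, the constant $C$ is independent of $A$ once $k$ is large.

Form $\gamma_\pm$ and $v_\pm$ from $\tau_j$ and $v_j$ as in Section \ref{sec:neck}. Write the harmonic extension to $B_r$ of the boundary values of $w_\pm-\gamma_\pm-v_\pm$ as
\begin{equation}\label{eq:harm}
 \alpha_\pm+h_\pm,
\end{equation}
where $\alpha_\pm$ is affine and $h_\pm$ has vanishing $1$-jet at $0$. By \eqref{eq:w} and the scaling estimates of Lemma \ref{lem:neck}(ii), which do not involve $h_\pm$, the triple $(\tau_j,v_j,h_\pm)$ is a neck datum for a constant $\Lambda$ independent of $A$ and $\eta$.

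Place its two fillings in $\R^d$ by the frames $\Phi_j^\pm$. Each of them has size $O(r)$ and is $O(\kappa)$-close in slope to the respective tangent plane. The lower filling is therefore the image of $f+\tilde u_j^-$, for a normal section $\tilde u_j^-$ over a domain $\Omega_j^-\subset N$ contained in the ball of radius $2r$ about $o_j$. Likewise the upper filling is the image of $g_j+\tilde u_j^+$ over a domain $\Omega_j^+\subset E_j$. These sections are of class $W^{2,p}$, with $\Cscr^1$ norm $O(\eta)+o(1)$. Let $\sigma_j^\pm$ equal $\Hcal(\tilde u_j^\pm)$ on the part of $\Omega_j^\pm$ corresponding to $|x|<3r/4$, and zero elsewhere.

We now define the image of our element of $\Xcal$ by
\begin{equation}\label{eq:map}
 s'=\sum_j\sigma_j^--H_f-e,\qquad s_j'=\sigma_j^+,\qquad(a_j^\pm)'=a_j^\pm+\alpha_\pm,
\end{equation}
with $v_j'$ given by \eqref{eq:vnew}.

\smallskip
{\bf Step 4: the map has a fixed point.}
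We check that the image lies in $\Xcal$. By Lemma \ref{lem:neck}(i), $v_j'\in\Vcal$.

The map $(a_j^\pm)'$ is the affine part of the harmonic extension of $w_\pm+a_j^\pm-\gamma_\pm-v_\pm$. By \eqref{eq:what} and \eqref{eq:w},
\[
 |(a_j^\pm)'|\le C_A\ell\rho^{1/8}+C\kappa^2+C\ell\le\kappa
\]
for large $k$.

By \eqref{eq:H} and Lemma \ref{lem:neck}(iii), $\|\sigma_j^\pm\|_{L^p}\le C\ell^{n/p}$. Hence the norm of $s_j'$ is at most $\vartheta$ for large $k$. The sections $\sigma_j^-$ have disjoint supports and $k\ell^n=2c_2$, so $\|s'\|_{L^p}$ is bounded by a constant independent of $A$, $\eta$ and $\vartheta$. We take $A$ to be this constant.

The frames $\Phi_j^-$ and $\widehat\Phi_j^-$ differ by a rotation through an angle $O(\kappa)$ and a translation. So \eqref{eq:H} and Lemma \ref{lem:neck}(iii) give the equality of vectors in $\R^d$
\[
 \int_N\sigma_j^-\,\dvol_f=\pi_{o_j}\hat q_j+o(\ell^n)=q_j(e)+o(\ell^n).
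\]
Let $\varphi\in\Cscr^1(N,\R^d)$. On $Z_i$, and on the supports of the $\sigma_j^-$ belonging to $y_i$, replace $\varphi$ by $\varphi(y_i)$. Since $H_f$ and $e$ are supported in $W$, \eqref{eq:cell} yields
\[
 \Bigl|\int_N\langle s',\varphi\rangle\,\dvol_f\Bigr|\le o(1)\|\varphi\|_{\Cscr^1}.
\]
Thus $s'$ is bounded in $L^p$ and tends weakly to zero as $k\to\infty$, uniformly over $\Xcal$. By the compactness of $L^p\subset W^{-1,p}$, we get $\|s'\|_{W^{-1,p}}\le\vartheta$ for large $k$.

Fix such a $k$. To prove continuity, take a weakly convergent sequence in $\Xcal$. By Lemmas \ref{lem:solve} and \ref{lem:plane}, the solutions of \eqref{eq:bases} converge locally in $\Cscr^1$. Hence the numbers $\tau_j$ and the frames converge. The maps $w_\pm$, $h_\pm$, $\psi_\pm$ and $v_j$ converge locally in $\Cscr^1$ and stay bounded in $W^{2,p}$. The sections $\sigma_j^\pm$ and the argument of $\Gcal$ in \eqref{eq:vnew} are bounded in $L^p$. By (F3), they converge weakly away from the boundaries of the limiting domains. These boundaries have measure zero, so the convergence is weak everywhere. Since $\Gcal$ is bounded and linear, it is weakly continuous.

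The Schauder--Tychonoff theorem now provides a fixed point.

\smallskip
{\bf Step 5: the immersion.}
At the fixed point, every neck is minimal because $v_j'=v_j$. Also $\alpha_\pm=0$, so \eqref{eq:fill} and \eqref{eq:harm} show that $\psi_\pm=w_\pm$ on $bB_r$. This means that $\tilde u_j^-=u$ on $b\Omega_j^-$ and $\tilde u_j^+=u_j$ on $b\Omega_j^+$. By \eqref{eq:bases} and \eqref{eq:map},
\begin{equation}\label{eq:final}
 \Hcal(u)=\sum_j\sigma_j^-,\qquad\Hcal(u_j)=H_{g_j}+e_j+\sigma_j^+.
\end{equation}
The fillings are minimal over $|x|>r/2$, where they agree with the neck. Hence $\Hcal(\tilde u_j^\pm)=\sigma_j^\pm$ on all of $\Omega_j^\pm$. For large $k$, both $H_{g_j}$ and $e_j$ vanish on $\Omega_j^+$. By (F2), we conclude that
\[
 u=\tilde u_j^-\ \text{ on }\Omega_j^-,\qquad u_j=\tilde u_j^+\ \text{ on }\Omega_j^+.
\]
In other words, $f+u$ contains the lower filling and $g_j+u_j$ contains the upper one.

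Let $\Delta_j$ and $\Delta_j'$ be the parts of $\Omega_j^-$ and $\Omega_j^+$ corresponding to $|x|\le3r/4$, and let $S_j$ be the translation by $\tau_jT\bn$. Define $F$ to be
\begin{itemize}
\item $f+u$ on $N\setminus\bigcup_j\Delta_j$;
\item the $j$-th neck, moved by $\Phi_j^-S_j$, on the $j$-th cylinder;
\item $g_j+u_j$, moved by $\Phi_j^-S_j^2(\Phi_j^+)^{-1}$, on $E_j\setminus\Delta_j'$.
\end{itemize}
These pieces agree over the annuli $r/2<|x|<r$, so they define an immersion of the connected sum. It is smooth by (F1), and \eqref{eq:final} gives (a).

The motions applied to the scions are within $O(\eta)+o(1)$ of the identity, in coordinates centered at $f(o_j)$. The necks have diameter $O(\ell)$. Hence (b)--(e) hold if $\eta$ is small and $k$ is large. For the $\Cscr^m$ estimate in (b) we use (F1), and for the planar ends in (d) we use Lemma \ref{lem:plane}.
\end{proof}

\section{Parametric h-principle for the inclusion $\Mgot(M,\R^d)\hookrightarrow\Igot(M,\R^d)$}\label{sec:PHP}

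On an open manifold, concentrated sources need not be replaced by necks, since they can be pushed to infinity. A compact set $K\subset M$ is {\em Runge} if $M\setminus K$ has no relatively compact component.

\begin{theorem}\label{th:PHP}
Let $M$ be an open manifold of dimension $n\ge2$, let $K\subset M$ be a compact Runge set, and let $Y_0\subset Y$ be compact metric spaces. Let $f_t\in\Igot(M,\R^d)$, $t\in Y$, be a continuous family such that
\begin{itemize}
\item[\rm(a)] every $f_t$ is minimal on a fixed neighborhood of $K$;
\item[\rm(b)] $f_t$ is minimal on $M$ for all $t$ in a neighborhood $Y_1$ of $Y_0$.
\end{itemize}
Given $\epsilon>0$ and $m\in\N$, there is a homotopy $f_t^\sigma\in\Igot(M,\R^d)$, $\sigma\in[0,1]$, such that
\begin{itemize}
\item[\rm(1)] $f_t^\sigma=f_t$ if $\sigma=0$ or $t\in Y_0$;
\item[\rm(2)] every $f_t^\sigma$ is minimal near $K$, and $\|f_t^\sigma-f_t\|_{\Cscr^m(K)}<\epsilon$;
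\item[\rm(3)] $f_t^\sigma$ is minimal on $M$ if $\sigma=1$ or $t\in Y_1$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:WHE}]
Let $Y$ be a closed ball and $Y_0$ its boundary. A map $(Y,Y_0)\to(\Igot,\Mgot)$ satisfies (b) after a radial reparametrization. Theorem \ref{th:PHP} with $K=\varnothing$ deforms it into $\Mgot$ relative to $Y_0$. Hence all relative homotopy sets of the pair are trivial, and every path component of $\Igot$ meets $\Mgot$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:PHP}]
Let $K'\supset K$ be compact. We first construct a homotopy satisfying (1) and (2), which stays minimal on $M$ for $t\in Y_1$, and whose final maps are minimal on a fixed neighborhood of $K'$.

Choose a connected, smoothly bounded compact domain $N\subset M$ with $K'\subset\mathring N$, and a disc $\Delta_0\subset\mathring N\setminus K$. For small $\ell$ there are uniformly bounded smooth functions $\beta_\ell$ on $N$, converging weakly to $1$ as $\ell\to0$, each supported in finitely many pairwise disjoint discs of diameter $O(\ell)$ which avoid $bN\cup b\Delta_0$. To find them, partition $\Delta_0$ and $N\setminus\Delta_0$ into cells of diameter $O(\ell)$, each containing a ball of radius $\ell$. In each of these balls put a bump function whose integral is the volume of the cell.

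The sections $s_t=(\beta_\ell-1)H_{f_t}$ are uniformly bounded, and they tend to zero in $W^{-1,p}$ uniformly in $t$. For small $\ell$, Lemma \ref{lem:solve} with $U=\mathring\Delta_0$ gives a continuous family of smooth solutions of
\[
 \Hcal(u_t^\sigma)=(1-\sigma+\sigma\beta_\ell)H_{f_t}+e_t^\sigma\qquad\text{on }N.
\]
They are as small in $\Cscr^1$ as we wish, and they vanish if $\sigma=0$ or $t\in Y_1$. Extend them to compactly supported maps $M\to\R^d$ by Seeley's linear extension operator \cite{Seeley}, which is bounded in every $\Cscr^i$ norm. Then $f_t+u_t^\sigma$ is a homotopy of immersions of $M$. It satisfies (2) by (F1).

For small $\ell$, every $H_{f_t}$ vanishes on those small discs which meet $K$. So all the maps $f_t+u_t^1$ are minimal on $\mathring N\setminus\Delta$, where $\Delta\subset\mathring N\setminus K$ is a finite union of pairwise disjoint discs, independent of $t$.

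Since $K$ is Runge, every component of $\mathring N\setminus K$ meets $\mathring N\setminus K'$. As $n\ge2$, there is an isotopy $\Psi_\sigma$ of $M$, with compact support in $\mathring N\setminus K$, such that $\Psi_0=\mathrm{id}$ and $\Psi_1(\Delta)\cap K'=\varnothing$. Indeed, we may shrink the discs and then move them along arcs. Choose a continuous function $\lambda\colon Y\to[0,1]$ which vanishes on $Y_0$ and equals $1$ outside $Y_1$. Continue the homotopy by
\[
 (f_t+u_t^1)\circ\Psi_{\sigma\lambda(t)}^{-1},\qquad\sigma\in[0,1].
\]
This changes nothing near $K$ or for $t\in Y_0$. For $t\in Y_1$, these maps are reparametrizations of the minimal immersion $f_t$. For $t\notin Y_1$, the final map is minimal on the neighborhood $\mathring N\setminus\Psi_1(\Delta)$ of $K'$. This completes the construction.

Now exhaust $M$ by compact Runge sets $K=K_0\subset K_1\subset\cdots$, with $K_i\subset\mathring K_{i+1}$. Apply the construction successively to the pairs $K_i\subset K_{i+1}$, running the $i$-th homotopy during the interval $[1-2^{-i},1-2^{-i-1}]$. Make the $i$-th homotopy so small in $\Cscr^{m+i}(K_i)$ that the maps converge in $\Cscr^\infty$ to immersions as $\sigma\to1$, uniformly in $t$, with total error less than $\epsilon$ on $K$. The limit maps are minimal on $M$, and the resulting homotopy satisfies (1)--(3).
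\end{proof}

\section{Complete bounded minimal submanifolds with Cantor ends}\label{sec:CY}

In this last section we prove Theorem \ref{th:CY}. We apply Theorem \ref{th:graft} with scions which are capped catenoids. A catenoid can be tangent to a given plane while its two ends lie in almost any prescribed direction, and this lets us gain length with little displacement.

Fix a Riemannian metric on the closed manifold $N$. A pair $(f,D)$ is {\em admissible} if $D\subset N$ is a smoothly bounded compact domain, possibly disconnected, and $f\colon N\to\R^d$ is an immersion which is minimal near $N\setminus\mathring D$.

\begin{lemma}\label{lem:CY}
Let $(f,D)$ be admissible, and let $g\colon N\to\R^d$ be continuous with $|f-g|\le b\le1$. Given $\delta\in(0,1)$, $\epsilon>0$ and $m\in\N$, there is an admissible pair $(f',D')$ such that
\begin{itemize}
\item[\rm(i)] $D'\subset\mathring D$ is a finite union of pairwise disjoint discs of diameter less than $\epsilon$, and every component of $D$ contains at least two of them;
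\item[\rm(ii)] $\|f'-f\|_{\Cscr^m(N\setminus\mathring D)}<\epsilon$;
\item[\rm(iii)] $|f'-g|^2\le b^2+3\delta^2$ on $N$;
\item[\rm(iv)] every path from $N\setminus\mathring D$ to $D'$ has length at least $\delta/2$ in the metric induced by $f'$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\theta>0$ be small compared with $\delta$. The normal lines of $\Ccal$ in $\R^n\times\R\bn$ make every angle in $(0,\pi/2]$ with the axis. Choose finitely many points of $\Ccal$ at which these angles are $\theta$-dense in $[0,\pi/2]$. Rescale $\Ccal$ so that these points lie within $\theta\delta$ of the origin and its half-height is less than $\theta\delta/2$.

Keep the part $|x|\le\delta$ of the rescaled catenoid, and continue its profile curve at both ends back to the axis. This gives a smooth sphere of revolution $E$, which we may take to lie in $\{|x|\le(1+\theta)\delta,\ |y|\le\theta\delta\}$. The complement in $E$ of the catenoidal part $|x|<3\delta/4$ consists of two discs, the {\em caps}. Let $U$ be the complement of the catenoidal part $|x|\le7\delta/8$. Marking one of the chosen points, we obtain finitely many scions.

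Let $o\in\mathring D$ and put $X=f(o)-g(o)$. Choose an $(n+1)$-dimensional subspace containing $X$ and the tangent space of $f$ at $o$. Inside the corresponding affine subspace through $f(o)$, we can place one of our scions so that it is tangent to $f$ at $o$ and its axis makes an angle at most $\theta$ with the line $\R X$. (If $X=0$, any of them will do.) Every point of this scion has the form $f(o)+\xi+O(\theta\delta)$, where $\xi\perp X$ and $|\xi|\le\delta$. By Pythagoras' theorem, if $\theta$ is small enough, its squared distance from $g(o)$ is at most $b^2+2\delta^2$.

Apply Theorem \ref{th:graft} with these scions, with $V=\mathring D$, with a set $W$ meeting every component of $D$, and with a small number $\epsilon'$ in place of $\epsilon$. The scions are standard spheres, so we obtain an immersion $f'$ of $N$ itself. The $j$-th cylinder and scion now lie in the disc $\Delta_j$. Let $D'$ be the union of all the caps.

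By (a), the pair $(f',D')$ is admissible. Conditions (i) and (ii) follow from (e) and (b). Condition (iii) follows from (b)--(e), the estimate above, and the uniform continuity of $g$. Finally, a path from $N\setminus\mathring D$ to a cap of $E_j$ passes through the $j$-th cylinder and later reaches the boundary of that cap. The images of these two sets are at distance at least $3\delta/4-\theta\delta-2\epsilon'\ge\delta/2$. This gives (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:CY}]
We may assume that $\epsilon<1$. Choose $D_0\subset N\setminus K$ such that $(f_0,D_0)$ is admissible, where $f_0=f$. We apply Lemma \ref{lem:CY} repeatedly to obtain admissible pairs $(f_i,D_i)$, grouping the steps into consecutive blocks.

The $j$-th block, $j\ge1$, consists of $L_j$ steps with $\delta=1/L_j$, where $\sqrt{3/L_j}<2^{-j}\epsilon$. Throughout the block, $g$ is the immersion with which the block begins, and initially $b=0$. By (iii), all immersions in the block are within $\sqrt{3L_j\delta^2}<2^{-j}\epsilon$ of $g$. Hence $f_i$ converges uniformly on $N$ to a continuous map $F$ with $|F-f|<\epsilon$. If $\delta_i$ is the value of $\delta$ used in passing from $f_i$ to $f_{i+1}$, then $\sum_i\delta_i=\infty$, because each block contributes $1$.

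We let the diameters in (i) tend to zero. Then $\Gamma=\bigcap_iD_i$ is compact, totally disconnected and without isolated points, so it is a Cantor set. We also let the orders of approximation in (ii) tend to infinity, and the errors decrease so fast that the following hold:
\begin{itemize}
\item $f_i\to F$ smoothly on compact subsets of $N\setminus\Gamma$;
\item $\|F-f\|_{\Cscr^m(K)}<\epsilon$;
\item $|dF(\xi)|\ge\frac12|df_i(\xi)|$ for every $i$ and every tangent vector $\xi$ over $N\setminus\mathring D_i$.
\end{itemize}
Then $F$ is a minimal immersion on $N\setminus\Gamma$.

For every large $i$, a divergent path in $N\setminus\Gamma$ contains a subpath in $D_i\setminus\mathring D_{i+1}$ joining $bD_i$ to $bD_{i+1}$. These subpaths can be chosen with disjoint interiors. By (iv), the $i$-th one has length at least $\delta_i/4$ in the metric induced by $F$. The path therefore has infinite length, and $F|_{N\setminus\Gamma}$ is complete.
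\end{proof}

\begin{thebibliography}{99}

\bibitem{ADFL} A.~Alarc\'on, B.~Drinovec Drnov\v sek, F.~Forstneri\v c, and F.~J. L\'opez. Every bordered Riemann surface is a complete conformal minimal surface bounded by Jordan curves. {\em Proc. Lond. Math. Soc.}, 111:851--886, 2015.

\bibitem{AFL} A.~Alarc\'on, F.~Forstneri\v c, and F.~J. L\'opez. {\em Minimal surfaces from a complex analytic viewpoint}. Springer, 2021.

\bibitem{AL} A.~Alarc\'on and F.~J. L\'opez. Algebraic approximation and the Mittag-Leffler theorem for minimal surfaces. {\em Anal. PDE}, 15:859--890, 2022.

\bibitem{Anderson} M.~T. Anderson. The compactification of a minimal submanifold in Euclidean space by the Gauss map. IH\'ES preprint, 1984.

\bibitem{AP} C.~Arezzo and F.~Pacard. Complete, embedded, minimal $n$-dimensional submanifolds in $\mathbb C^n$. {\em Comm. Pure Appl. Math.}, 56:283--327, 2003.

\bibitem{Aron} N.~Aronszajn. A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order. {\em J. Math. Pures Appl.}, 36:235--249, 1957.

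\bibitem{AM} S.~Aryan and A.~D. McWeeney. On the Calabi--Yau conjectures for minimal hypersurfaces in higher dimensions. arXiv:2602.16048, 2026.

\bibitem{Bartnik} R.~Bartnik. The mass of an asymptotically flat manifold. {\em Comm. Pure Appl. Math.}, 39:661--693, 1986.

\bibitem{CM} D.~Cioranescu and F.~Murat. A strange term coming from nowhere. In {\em Topics in the mathematical modelling of composite materials}, pages 45--93. Birkh\"auser, 1997.

\bibitem{FP} S.~Fakhi and F.~Pacard. Existence result for minimal hypersurfaces with a non-zero finite number of planar ends. {\em Manuscripta Math.}, 103:465--512, 2000.

\bibitem{F} F.~Forstneri\v c. The Calabi--Yau problem for minimal surfaces with Cantor ends. {\em Rev. Mat. Iberoam.}, 39, 2023.

\bibitem{FL} F.~Forstneri\v c and F.~L\'arusson. The parametric h-principle for minimal surfaces in $\R^n$ and null curves in $\mathbb C^n$. {\em Comm. Anal. Geom.}, 27:1--45, 2019.

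\bibitem{Gromov} M.~Gromov. {\em Partial differential relations}. Springer, 1986.

\bibitem{Hirsch} M.~W. Hirsch. Immersions of manifolds. {\em Trans. Amer. Math. Soc.}, 93:242--276, 1959.

\bibitem{Kap} N.~Kapouleas. Doubling and desingularization constructions for minimal surfaces. arXiv:1012.5788, 2010.

\bibitem{Lax} P.~D. Lax. A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations. {\em Comm. Pure Appl. Math.}, 9:747--766, 1956.

\bibitem{LM} R.~B. Lockhart and R.~C. McOwen. Elliptic differential operators on noncompact manifolds. {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci.}, 12:409--447, 1985.

\bibitem{Lopez} F.~J. L\'opez. Uniform approximation by complete minimal surfaces of finite total curvature in $\R^3$. {\em Trans. Amer. Math. Soc.}, 366:6201--6227, 2014.

\bibitem{Nad} N.~Nadirashvili. Hadamard's and Calabi--Yau's conjectures on negatively curved and minimal surfaces. {\em Invent. Math.}, 126:457--465, 1996.

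\bibitem{Schoen} R.~Schoen. Uniqueness, symmetry, and embeddedness of minimal surfaces. {\em J. Differential Geom.}, 18:791--809, 1983.

\bibitem{Seeley} R.~T. Seeley. Extension of $C^\infty$ functions defined in a half space. {\em Proc. Amer. Math. Soc.}, 15:625--626, 1964.

\end{thebibliography}

\end{document}
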